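\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\est}{est}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\ceil}[1]{\left\lceil{#1}\right\rceil}
\newcommand{\floor}[1]{\left\lfloor{#1}\right\rfloor}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbZ}{\mathbb Z}

\title{Truly Sublinear Distance Labeling at Logarithmic Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a distance labeling scheme every node of an $n$-node graph receives a bit
string, and the distance between two nodes must be recoverable from their two
strings. For bounded degree graphs the best published bounds on the label size
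are $\Omega(\sqrt n)$ and $O(n\log\log n/\log n)$. No bound of the form
$O(n^{1-\gamma})$ has appeared, even for graphs of diameter $O(\log n)$.

We give a labeling scheme for shortest paths with at most $h$ edges in graphs
of low degree. It saves a factor of roughly $n^{1/\polylog h}$ over the trivial
scheme. From it we derive the following.

\textbf{1.} Bounded degree graphs of diameter $O(\log n)$, and in particular
all bounded degree expanders, have exact distance labels of $O(n^{1-\gamma})$
bits for a constant $\gamma>0$. Hub labels, on which the sublinear schemes of
Alstrup et al.\ [ESA 2016] and Gawrychowski et al.\ [DISC 2016] are built, need
size $n^{1-o(1)}$ on this family. Thus general labels are polynomially shorter
than hub labels.

\textbf{2.} All unweighted undirected graphs, of any density and diameter, have
labels of $O(n^{1-\gamma})$ bits that return each distance $d$ with additive
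error at most $\max\{2,\eps d\}$. Here $\eps>0$ is any constant and
$\gamma=1/\polylog(1/\eps)$.

Whether exact labels of $O(n^{1-\gamma})$ bits exist for bounded degree graphs
of arbitrary diameter remains open.
\end{abstract}

\section{Introduction}

A \emph{labeling scheme}~\cite{KNR92} spreads the description of a graph over
its nodes. Each node gets a string, its \emph{label}, and a query about two
nodes has to be answered from their labels, without access to the graph. The
\emph{size} of a scheme is the length of the longest label it uses on a given
family of graphs. This paper is about distance queries. Graphs are unweighted
unless edge lengths are mentioned.

\paragraph{Exact distances}
For general graphs the optimal size is $\Theta(n)$~\cite{GPPR04,AGHP16}. For
bounded degree graphs Gavoille et al.~\cite{GPPR04} proved a lower bound of
$\Omega(\sqrt n)$ and asked for better upper bounds. The first $o(n)$ bound is
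due to Alstrup, Dahlgaard, Knudsen and Porat~\cite{ADKP16}. Improving on
Bollob\'as et al.~\cite{BCE05}, they encode all distances of at least $D$ with
$O(\frac nD\log^2D)$ bits, and they let each node list the nodes closer than
$D$. Such a list may contain the whole graph once $D$ is a large multiple of
$\log n$, so the saving is about a logarithmic factor. Gawrychowski et
al.~\cite{GKU16} refined the bound to $O(n\log\log n/\log n)$. For both
schemes, the expensive pairs are those at distance $\Theta(\log n)$.

\paragraph{Hub labels and Sum-Index}
The schemes of~\cite{ADKP16,GKU16} are \emph{hub labelings}~\cite{CHKZ03}: each
node stores its distances to a set of hubs, and any two nodes share a hub on a
shortest path between them. Kosowski, Uzna\'nski and Viennot~\cite{KUV19} found
two obstacles to a polynomial saving. First, some graphs of degree three need
$n/2^{O(\sqrt{\log n})}$ hubs per node. Second, any distance labeling of sparse
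graphs yields a protocol of about the same cost for \emph{Sum-Index}. In that
problem two players know $S\in\{0,1\}^n$, one knows $i$, the other knows $j$,
and each sends one message to a referee who must output $S_{(i+j)\bmod n}$.
Kopelowitz, Korin and Roditty~\cite{KKR26} extended the reduction to constant
distances in slightly denser graphs. They record Ambainis'
$n/2^{\Theta(\sqrt{\log n})}$ protocol~\cite{Amb96} as the best one known, and
derive lower bounds from the conjecture that Sum-Index needs $n^{1-o(1)}$ bits.

\paragraph{Approximate distances}
In undirected graphs, labels of $\tilde O(\sqrt n)$ bits give stretch
$3$~\cite{TZ05}. Smaller stretch, or additive error $1$, requires $\Omega(n)$
bits, since it decides adjacency in bipartite graphs. For additive error
$r\ge2$, the scheme of~\cite{ADKP16} has size
$O(\frac nr\cdot\frac{\polylog(r\log n)}{\log n})$.

\subsection{Related work}
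Our labels contain exclusive-ors of many unrelated pieces of data, and the other
label is used to cancel all pieces but one. This idea underlies the sublinear
protocols of Pudl\'ak, R\"odl and Sgall~\cite{PRS97} and the \emph{coded
caching} of Maddah-Ali and Niesen~\cite{MN14}. Li et al.~\cite{LMYA18} applied
it to the shuffle step of MapReduce.

The design that tells which pieces to combine is a form of placement delivery
array~\cite{YCTC17}. Shanmugam et al.~\cite{STD17} obtained designs of
polynomial size from the nearly complete Ruzsa--Szemer\'edi graphs of Alon,
Moitra and Sudakov~\cite{AMS12}. We need a design that is close to optimal for
many cache sizes at once, and we construct one in
Section~\ref{sec:batches}. It combines the shifts of~\cite{YCTC17} with the
sums over nearly disjoint sets used by Fischer et al.~\cite{FLN02}. The other
ingredients are standard pointer doubling, and the idea from~\cite{ADKP16} of
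sampling hubs and then promoting the few nodes that the sample serves badly.

\subsection{Our results}
We say that a scheme is \emph{exact up to $D$} if it never underestimates a
distance and returns $\dist(u,v)$ whenever $\dist(u,v)\le D$. This is the
counterpart of the $D$-preserving schemes of~\cite{BCE05,ADKP16}. Throughout,
$c>0$ is the absolute constant of Theorem~\ref{thm:hop}.

\paragraph{Bounded degree and sparse graphs:}
Our main result is a polynomial saving for all distances of order $\log n$.

\begin{theorem}\label{thm:main}
For all constants $\Delta$ and $C$ there is a $\gamma>0$ such that directed or
undirected graphs with $n$ nodes and maximum degree $\Delta$ have a labeling
scheme of size $O(n^{1-\gamma})$ that is exact up to $C\log n$. In particular,
those of diameter at most $C\log n$ have exact distance labels of
$O(n^{1-\gamma})$ bits.
\end{theorem}

The theorem covers every family of bounded degree expanders. It also gives
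distance and reachability labels for bounded degree acyclic digraphs of depth
$O(\log n)$. No hub labeling can match it, because the lower bound
of~\cite{KUV19} can be adapted to logarithmic diameter.

\begin{theorem}\label{thm:hub}
For infinitely many $n$ there is an undirected graph with $n$ nodes, maximum
degree $4$ and diameter $O(\log n)$ in which every hub labeling has at least
$n/2^{O(\sqrt{\log n})}$ hubs per node on average.
\end{theorem}

For unbounded degrees and longer distances we obtain a tradeoff.

\begin{theorem}\label{thm:sparse}
For every $D\ge2$, directed or undirected graphs with $n$ nodes and $m$ edges
have a labeling scheme that is exact up to $D$ and has size
\[
  O\!\left(\frac{(m+Dn)\log n}{n^{c/\log^6(2D)}}\right).
\]
\end{theorem}

For graphs with $n\polylog n$ edges and polylogarithmic diameter this is
$n^{1-\Omega(1/(\log\log n)^6)}$, still far below the bound of
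Theorem~\ref{thm:hub}.

\paragraph{Approximate labeling schemes:}
If a small error is allowed, no assumption on degree or diameter is needed.

\begin{theorem}\label{thm:add}
For every $0<\eps\le1$, undirected graphs with $n$ nodes have a labeling scheme
of size
\[
  O\!\left(\eps^{-1}\,n^{1-c/\log^6(8/\eps)}\log^2n\right)
\]
that, for nodes at distance $d$, returns a value between $d$ and
$d+\max\{2,\eps d\}$.
\end{theorem}

By the bipartite example above, the constant $2$ cannot be lowered.

\paragraph{$h$-hop labeling schemes:}
All three upper bounds come from one theorem. In a graph with edge lengths, let
$\dist^h(u,v)$ be the least length of a path from $u$ to $v$ with at most $h$
edges, and $\infty$ if there is no such path.

\begin{theorem}\label{thm:hop}
There is an absolute constant $c>0$ with the following property. Let $h\ge2$ be
a power of two and let $s$ be an integer with $1\le s\le n^{c/\log^6h}$. Then
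$n$-node digraphs with in- and out-degrees at most $s$ and integer edge lengths
in $[0,n^{O(1)}]$ have a labeling scheme for $\dist^h$ of size
\[
  O\!\left(\frac{hn}{s}\log n\right).
\]
\end{theorem}

It is essential that the exponent is $1/\polylog h$ and not $1/h$. To cover
$C\log n$ edges in $h$ hops we pass to a power of the graph, of degree
$n^{O(1/h)}$. For a large constant $h$, this is below the permitted degree
$n^{c/\log^6h}$.

These results fall short of a bound $O(n^{1-\gamma})$ for all sparse graphs.
Combining Theorem~\ref{thm:sparse} with a $D$-preserving scheme saves only a
subpolynomial factor. Also, our constants $c$ and $\gamma$ are very small, so a
polynomial gap to the $\Omega(\sqrt n)$ lower bound remains.

\section{Preliminaries}
Logarithms are binary, and $[k]=\{1,\dots,k\}$. An undirected edge is treated as
two opposite arcs.

We use one tail bound. Bellare and Rompel~\cite{BR94} show that if $t\ge4$ is
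even and $X$ is a sum of $t$-wise independent variables in $[0,1]$, then
$\Pr[|X-\mathbf EX|\ge A]\le8((t\,\mathbf EX+t^2)/A^2)^{t/2}$. With $t=12$, it
follows for every $\mu\ge\max\{\mathbf EX,12\}$ that
\begin{equation}\label{eq:tail}
  \Pr[X\ge2\mu]\le8\,(24/\mu)^6 .
\end{equation}
If $F\le N$ is a power of two, a $12$-wise independent uniform map $[N]\to[F]$
can be specified by a seed of $O(\log N)$ bits. It suffices to truncate the
values of a random polynomial of degree at most $11$ over the field with
$2^{\ceil{\log N}}$ elements.

\paragraph{Labeling schemes}
An encoder sees the graph and assigns the labels. A decoder, which is the same
for all graphs of the family, receives the labels of $u$ and $v$ in this order
and answers the query. The decoder knows $n$ and the parameters of the scheme.
All our schemes are correct on every query. The decoders run in polynomial time
and the encoders in expected polynomial time.

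\section{$h$-hop distance labeling schemes}\label{sec:hop}

We prove Theorem~\ref{thm:hop} by letting the decoder replay a small part of a
parallel computation of all distances to $v$. The computation takes place in the
following model.

\begin{definition}
An \emph{$R$-round protocol of capacity $\kappa$} runs on $N$ named processors.
The \emph{state} of a processor is a multiset of at most $\kappa$ words of
$O(\log N)$ bits. All processors can read a common string, the \emph{hint}. In
each round, each processor sends at most $\kappa$ \emph{messages}, where a
message consists of a destination and a word. These messages are a fixed
function of the round, the name of the processor, its state and the hint. Its
next state is the multiset of words sent to it.

An \emph{instance} consists of one assignment of initial states and a set of at
most $N$ hints. We require that, in the run with any of these hints, no
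processor receives more than $\kappa$ messages in a round.
\end{definition}

A processor retains data by sending it to itself. In our application the initial
states describe the graph, and there is one hint for each target $v$.

The label of $u$ will contain the initial states of a small fraction of the
processors. The label of $v$ will contain its hint and a compressed record of
the messages of its run. From the states of a fraction of the processors at one
time, the decoder uses this record to recover the states of a smaller fraction
one round later. At the end it still knows the state of the one processor that
has the answer for $u$. Section~\ref{sec:batches} constructs the design behind
the compression, Section~\ref{sec:sim} describes the replay, and
Section~\ref{sec:doubling} gives a protocol with $O(\log h)$ rounds.

\subsection{A coding-based approach}\label{sec:batches}
Suppose that data is divided into \emph{colors} and decoders into
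\emph{classes}, and that each class \emph{holds} the data of a few colors. Each
class $j$ wants, for each color $z$, a packet $P(j,z)$ that can be computed from
the data of color $z$. If $j$ holds $z'$ and $j'$ holds $z$, then the single
string $P(j,z)\oplus P(j',z')$ serves both classes. The next lemma lets us
combine $2^{k-x}$ packets at a time, while each class holds little more than a
$2^{-x}$ fraction of the colors.

\begin{lemma}\label{lem:batch}
Let $k,w\ge1$ and $x\in[k]$ be integers. Let $J=\{0,1\}^k$ be the set of
classes and $Z=\bbZ_{2w}^{6kw^2}$ the set of colors. There is a relation
``$j$ holds $z$'' such that:
\begin{enumerate}
\item[(a)] Every color is held by some class. Every class holds at most a
  $2^{-x}\exp(2k/\sqrt w)$ fraction of the colors.
\item[(b)] The set $J\times Z$ can be partitioned into $2^x|Z|$ \emph{batches}
  such that $j$ holds $z'$ whenever $(j,z)$ and $(j',z')$ are distinct members
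  of a batch.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the strings of length $kw$ over the alphabet $[6w]$. The fraction of
them that agree with a given string in at least $k$ positions is at most
\[
  \binom{kw}{k}(6w)^{-k}\le(e/6)^k<2^{-k}.
\]
So we can greedily choose strings $\pi_i$, for $i\in\{0,1\}^{k-x}$, any two of
which agree in fewer than $k$ positions. Index the coordinates of $Z$ by
$[kw]\times[6w]$, and for $b\in[x]$ let
\[
  S_{i,b}=\{(p,\pi_i(p)) : (b-1)w<p\le bw\}.
\]
For fixed $i$ these sets are disjoint and have size $w$. Their unions
$S_i=\bigcup_bS_{i,b}$ satisfy $|S_i\cap S_{i'}|<k$ for $i\ne i'$.

For a color $z$, let $\sigma_i(z)\in\bbZ_{2w}^x$ be the vector whose $b$th entry
is the sum of $z$ over $S_{i,b}$. Partition $\bbZ_{2w}^x$ into the boxes
\[
  Q_a=\prod_{b\in[x]}\{a_bw,\dots,a_bw+w-1\},\qquad a\in\{0,1\}^x,
\]
and let $a_i(z)$ be the index of the box that contains $\sigma_i(z)$. Write a
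class as a pair $(i,a)\in\{0,1\}^{k-x}\times\{0,1\}^x$. We let $(i,a)$ hold $z$
if $\sigma_i(z)\in Q_a+\xi$ for some vector $\xi$ of nonnegative integers with
sum at most $k$.

\emph{Proof of (a).} The class $(i,a_i(z))$ holds $z$. For the second claim,
note that $\sigma_i(z)$ is uniform when $z$ is uniform. For each vector in
$\bbZ_{2w}^x$, consider the coordinatewise least $\xi\ge0$ such that the vector
lies in $Q_a+\xi$. In each coordinate, $w$ values have $\xi_b=0$, and one value
has $\xi_b=t$ for each $t\in[w]$. Put $\tau=1/\sqrt w$. The fraction of vectors
with $\sum_b\xi_b\le k$ is then at most
\[
  e^{\tau k}\left(\frac{w+\sum_{t\ge1}e^{-\tau t}}{2w}\right)^{x}
  \le2^{-x}e^{\tau k}\left(1+\frac1{\tau w}\right)^{x}
  \le2^{-x}\exp(2k/\sqrt w).
\]

\emph{Proof of (b).} For $\delta\in\{0,1\}^x$, let $y_i(\delta)\in Z$ be the
indicator vector of $\bigcup_{b:\delta_b=1}S_{i,b}$. Adding or subtracting
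$y_i(\delta)$ changes $\sigma_i$ by $w\delta$, so
$a_i(z\pm y_i(\delta))=a_i(z)\oplus\delta$. For each $z_0\in Z$ and each
$\delta$, form the batch
\[
  \bigl\{\,\bigl((i,a_i(z_0)),\ z_0+y_i(\delta)\bigr) : i\in\{0,1\}^{k-x}\bigr\}.
\]
A pair $((i,a),z)$ lies in exactly one batch, the one with
$\delta=a\oplus a_i(z)$ and $z_0=z-y_i(\delta)$. If $i'\ne i$, then
$y_{i'}(\delta)$ has fewer than $k$ ones in $S_i$. Hence
$\sigma_i(z_0+y_{i'}(\delta))=\sigma_i(z_0)+\xi$ for a nonnegative $\xi$ with
sum less than $k$. This shows that $(i,a_i(z_0))$ holds $z_0+y_{i'}(\delta)$.
\end{proof}

\subsection{A scheme for protocols with few rounds}\label{sec:sim}
We apply Lemma~\ref{lem:batch} once per round, with the same classes and
increasing values of $x$.

\begin{lemma}\label{lem:sim}
There is an absolute constant $0<c_0\le1$ with the following property. Fix an
$R$-round protocol of capacity $\kappa$ on $N$ processors, and let
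$2\le g\le N^{c_0/R^6}$. For every instance one can assign a string $A(p)$ to
each processor $p$ and a string $B(\eta)$ to each hint $\eta$, all of length
\[
  O\!\left(\frac{R\kappa^2N\log N}{g}\right),
\]
such that a decoder that does not depend on the instance computes, from $A(p)$,
$B(\eta)$ and $\eta$, the final state of $p$ in the run with hint $\eta$.
\end{lemma}

\begin{proof}
Let $\ell=\ceil{2\log g}$ and $k=(R+1)\ell$, and let $w$ be the least power of
two with $w\ge64(R+1)^2$. Take $J$ and $Z$ as in Lemma~\ref{lem:batch}. Then
$F=|Z|$ is a power of two, and
\[
  \log(2^kF)=k+6kw^2\log(2w)=O(R^6\log g).
\]
We choose $c_0$ so small that this implies
\begin{equation}\label{eq:small}
  2^kF\le\sqrt N .
\end{equation}
We also have $\exp(2k/\sqrt w)\le e^{\ell/4}\le2^{\ell/2}$.

Time $t\in\{0,\dots,R\}$ is the moment after $t$ rounds. At time $t$ we use the
relation and the batches of Lemma~\ref{lem:batch} for $x_t=(t+1)\ell$. We also
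use a $12$-wise independent coloring $\chi_t$ of the processors by $Z$, drawn
independently for each $t$. The runs of the protocol do not depend on these
colorings. Let $V_t(j)$ be the set of processors $p$ such that class $j$ holds
$\chi_t(p)$ at time $t$. By part (a),
\[
  \mathbf E|V_t(j)|\le\mu_t,\qquad\text{where }\mu_t=N2^{-x_t+\ell/2}.
\]
By~\eqref{eq:small} we have $\mu_t/F\ge\sqrt N$.

\emph{Balance.} We claim that both of the following hold with probability at
least $1/2$.
\begin{enumerate}
\item[(i)] $|V_t(j)|\le2\mu_t$ for all $t$ and $j$.
\item[(ii)] For every hint, every $t<R$, every class $j$ and every color $z$,
  at most $4\kappa\mu_{t+1}/F$ processors $p$ with $\chi_t(p)=z$ send a message
  to $V_{t+1}(j)$ in round $t+1$.
\end{enumerate}
By~\eqref{eq:tail}, each inequality in (i) fails with probability at most
$8\cdot24^6N^{-3}$. For an inequality in (ii), condition on a coloring
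$\chi_{t+1}$ with $|V_{t+1}(j)|\le2\mu_{t+1}$. The processors that send to
$V_{t+1}(j)$ then form a fixed set of size at most $2\kappa\mu_{t+1}$. Applying
\eqref{eq:tail} to $\chi_t$ gives the same bound on the failure probability. By
\eqref{eq:small} there are at most $2N^2$ inequalities in all, and
$N\ge F^2>32\cdot24^6$. The claim follows from a union bound. Fix colorings that
satisfy (i) and (ii).

\emph{The string $A(p)$.} By part (a) there is a class $j$ with $p\in V_R(j)$.
The string $A(p)$ contains $p$, this class $j$, the seeds of the colorings, and
the initial states of the processors in $V_0(j)$. Since $\mu_0\le N/g$, it has
$O((R+\kappa N/g)\log N)$ bits.

\emph{The string $B(\eta)$.} Consider the run with hint $\eta$. For $t<R$, let
the packet $P_t(j,z)$ be the sorted list of all messages of round $t+1$ whose
sender has $\chi_t$-color $z$ and whose destination lies in $V_{t+1}(j)$. By
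(ii), it has at most $4\kappa^2\mu_{t+1}/F$ messages. Pad all packets of this
round to a common length of $O(\kappa^2\mu_{t+1}\log N/F)$ bits. For each $t<R$
and each batch of time $t$, the string $B(\eta)$ contains the exclusive-or of
the packets $P_t(j,z)$ over the members $(j,z)$ of the batch. There are
$2^{x_t}F$ batches, and
\[
  2^{x_t}\mu_{t+1}=N2^{-\ell/2}\le N/g .
\]
So each round contributes $O(\kappa^2N\log N/g)$ bits.

\emph{Decoding.} Let $j$ be the class named in $A(p)$. The seeds determine all
colors and all sets $V_t(j')$. We show by induction on $t$ that the decoder can
compute the states of the processors in $V_t(j)$ at time $t$. For $t=0$ they are
part of $A(p)$.

Suppose they are known for some $t<R$, and let $z$ be any color. Consider
another member $(j',z')$ of the batch that contains $(j,z)$. By part (b), class
$j$ holds $z'$, so every processor of $\chi_t$-color $z'$ lies in $V_t(j)$. The
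decoder knows the states of these processors and the hint. It can therefore
compute all their messages, and in particular $P_t(j',z')$. Cancelling these
packets from the exclusive-or of the batch leaves $P_t(j,z)$. The packets
$P_t(j,z)$ for $z\in Z$ contain exactly the messages sent to $V_{t+1}(j)$ in
round $t+1$, and these determine the states in $V_{t+1}(j)$ at time $t+1$.

Since $p\in V_R(j)$, the decoder obtains the final state of $p$.
\end{proof}

The case $R=1$ explains why the reductions of~\cite{KUV19,KKR26} are no
obstacle. Let processor $i\in\bbZ_n$ start with the bit $S_i$ and, on hint $j$,
send it to processor $i-j$. The final state of processor $i$ is $S_{i+j}$. Hence
Sum-Index can be solved with $n^{1-\Omega(1)}$ bits, and the conjectured bound
$n^{1-o(1)}$ does not hold.

\subsection{Doubling the number of hops}\label{sec:doubling}
We now compute $h$-hop distances in $O(\log h)$ rounds by repeated squaring.
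Each squaring also squares the degrees, and we use the hint to bring them back
down.

Let $G$ be as in Theorem~\ref{thm:hop}, with $h=2^T$ and $2\le h<s\le n$. The
processors are the pairs $(x,i)$ with $x\in V(G)$ and $0\le i\le h$, so
$N=n(h+1)\le n^2$. We call $i$ the \emph{layer} of $(x,i)$. For $i<h$, draw an
arc of length $0$ from $(x,i)$ to $(x,i+1)$, and for each arc $(x,y)$ of $G$ an
arc of the same length from $(x,i)$ to $(y,i+1)$. The initial state of a
processor is the list of its outgoing arcs.

\begin{lemma}\label{lem:protocol}
There is a $4T$-round protocol of capacity $3s^6$ with the following property.
For every such $G$ and every node $v$ there is a hint $\eta_v$ of
$O(hn\log n/s)$ bits such that, for every node $u$, the value $\dist^h(u,v)$ is
a fixed function of $\eta_v$ and the final state of $(u,0)$.
\end{lemma}

\begin{proof}
Let $\phi(p)$ be the distance from processor $p$ to $(v,h)$ in the layered
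graph, so that $\phi((u,0))=\dist^h(u,v)$. Let $U_t$ be the set of processors
whose layer is less than $h$ and divisible by $2^t$.

The protocol has $T$ phases. After $t$ phases, each $p\in U_t$ has an estimate
$\est(p)$, possibly $\infty$, and a list $L(p)$ of processors that lie $2^t$
layers after it. With each $q\in L(p)$ it stores the length $\lambda(p,q)$ of
some path from $p$ to $q$. We call the pair $(p,q)$ an \emph{entry}. The
following invariants hold for all $p\in U_t$.
\begin{enumerate}
\item[(I1)] $\phi(p)=\min\bigl\{\est(p),\ \min_{q\in L(p)}(\lambda(p,q)+\phi(q))\bigr\}$.
\item[(I2)] $|L(p)|\le s^3$, and each processor occurs in at most $s^2$ of the
  lists.
\end{enumerate}
For $t=0$ we take $\est(p)=\infty$ and let $L(p)$ be the set of out-neighbors of
$p$. Both invariants hold, since $s+1\le s^2$.

Phase $t+1$ has four steps. Put $M=|U_{t+1}|=hn/2^{t+1}$. The hint has a
separate part for each phase, and we construct these parts in order.

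\emph{Step 1: join (two rounds).} Each $p\in U_{t+1}$ asks every $q\in L(p)$ for
its estimate and its list. Note that $q\in U_t$. Then $p$ lowers $\est(p)$ to
$\min_q(\lambda(p,q)+\est(q))$ if that is smaller. It replaces its list by
$\bigcup_{q\in L(p)}L(q)$ and gives a member $q'$ the length
$\min_q(\lambda(p,q)+\lambda(q,q'))$, where the minimum is over the $q$ whose
list contains $q'$. Processors outside $U_{t+1}$ discard their lists.
Substituting (I1) for $q$ into (I1) for $p$ shows that (I1) still holds. Each
list now has at most $s^6$ members, and each processor occurs in at most $s^4$
lists. All list members are among the $M$ processors whose layer is a positive
multiple of $2^{t+1}$.

\emph{Step 2: hubs (no communication).} The hint names a set $H$ of processors
and gives their values $\phi$. Each $p$ lowers $\est(p)$ to
$\min_{q\in L(p)\cap H}(\lambda(p,q)+\phi(q))$ if that is smaller. This
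preserves (I1). Call an entry $(p,q)$ \emph{useful} if, after this update,
\begin{equation}\label{eq:useful}
  \lambda(p,q)+\phi(q)<\est(p).
\end{equation}
We claim that there is a set $H$ of size at most $6M/s$ for which every $q$ has
at most $s^2$ useful entries $(p,q)$.

First put each of the $M$ possible list members into $H$ independently with
probability $1/s$. Sort $L(p)$ by $\lambda(p,q)+\phi(q)$. Its $i$th entry can be
useful only if none of the first $i$ members was sampled. So the expected number
of useful entries of $p$ is at most $\sum_{i\ge1}(1-1/s)^i<s$. By Markov's
inequality, with probability at least $1/3$ we have $|H|\le3M/s$ and at most
$3Ms$ useful entries in total. Fix such a sample, and add to $H$ every $q$ with
more than $s^2$ useful entries. There are at most $3M/s$ of them. Enlarging $H$
only lowers estimates, and no entry $(p,q)$ with $q\in H$ is useful. This proves
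the claim.

\emph{Step 3: filter (two rounds).} For each entry $(p,q)$, processor $p$ sends
its name and the key $\est(p)-\lambda(p,q)$ to $q$. Processor $q$ acknowledges
the $s^2$ largest keys, or all keys if there are fewer, breaking ties by name.
Entries that are not acknowledged are deleted.

Processor $q$ need not know $\phi(q)$. However, by~\eqref{eq:useful}, its useful
entries are exactly those whose key exceeds $\phi(q)$. They therefore have the
largest keys, and there are at most $s^2$ of them. So no useful entry is
deleted, and (I1) is preserved. Each processor now occurs in at most $s^2$
lists.

\emph{Step 4: long lists (no communication).} At most $Ms^2$ entries remain, so
at most $M/s$ processors have a list with more than $s^3$ members. The hint
gives $\phi(p)$ for each such $p$, and $p$ sets $\est(p)=\phi(p)$ and empties its
list. Now (I1) and (I2) hold for $t+1$.

After $T$ phases, the list of $(u,0)$ lies in layer $h$. There $\phi$ is $0$ at
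$(v,h)$ and $\infty$ elsewhere. We include $v$ in the hint, and then (I1) yields
$\dist^h(u,v)$. Computation that follows a round is performed as part of the
next round or, after the last round, by the function that extracts the answer.

The hint names at most $\sum_{t\ge0}7hn/(2^{t+1}s)\le7hn/s$ processors, each
with a value of $O(\log n)$ bits. A word can hold a tag and a constant number of
names and lengths. In any round a processor sends at most $s^6+1$ messages to
itself to retain its estimate and list. Apart from these, it sends and receives
at most $s^3(s^3+1)$ messages each. So capacity $3s^6$ suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hop}]
Let $c=c_0/(20\cdot4^6)$. If $s\le h$, each node can store its name and all its
$h$-hop distances in $O(n\log n)$ bits, which is within the bound. So assume
$s>h\ge2$.

Take the protocol of Lemma~\ref{lem:protocol}, with $R=4\log h\le4s$ and
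$\kappa=3s^6$. The initial states and the $n$ hints $\eta_v$ form an instance.
Let $g=R\kappa^2s$. Then
\[
  g\le36s^{14}\le s^{20}\le n^{c_0/R^6}\le N^{c_0/R^6},
\]
so Lemma~\ref{lem:sim} applies and gives strings of length
$O(N\log N/s)=O(hn\log n/s)$. The label of a node $x$ consists of $A((x,0))$,
$B(\eta_x)$ and $\eta_x$. Given the labels of $u$ and $v$, the decoder recovers
the final state of $(u,0)$ in the run with hint $\eta_v$, and from it
$\dist^h(u,v)$.
\end{proof}

\section{Bounded degree and sparse graphs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $h/\log^6h$ tends to infinity, there is a power of two $h\ge2$, depending
only on $C$ and $\Delta$, such that
\[
  \frac{C\log(\Delta+1)}{h}\le\gamma,\qquad\text{where }\gamma=\frac{c}{2\log^6h}.
\]
Let $r=\ceil{(C\log n)/h}$ and $s=\floor{n^{2\gamma}}$. Form a graph $G'$ on the
nodes of $G$ with an arc $(x,y)$ of length $\dist_G(x,y)$ whenever
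$1\le\dist_G(x,y)\le r$. Its in- and out-degrees are at most
$(\Delta+1)^r\le(\Delta+1)n^\gamma$, which is at most $s$ for large $n$.

We have $\dist^h_{G'}(u,v)\ge\dist_G(u,v)$ for all $u$ and $v$. If
$\dist_G(u,v)\le C\log n\le hr$, then a shortest path splits into at most $h$
pieces of length at most $r$, and equality holds. Applied to $G'$,
Theorem~\ref{thm:hop} gives labels of
$O(n^{1-2\gamma}\log n)=O(n^{1-\gamma})$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $h$ be the power of two in $[D,2D)$, and let $s=\floor{n^{c/\log^6(2D)}}$.
The set $Y$ of nodes incident with more than $s$ edges has size at most $2m/s$.
Every node stores its distances to and from the nodes of $Y$. It also stores its
label from Theorem~\ref{thm:hop} for the graph $G'$ obtained by deleting all
edges incident with $Y$. This takes $O((m+hn)\log n/s)$ bits. The decoder returns
\[
  \min\Bigl\{\dist^h_{G'}(u,v),\ \min_{y\in Y}\bigl(\dist_G(u,y)+\dist_G(y,v)\bigr)\Bigr\}.
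\]
This is never an underestimate. A shortest path with at most $D$ edges either
meets $Y$ or lies in $G'$, and in both cases the answer is exact.
\end{proof}

\subsection{Lower bound for hub labels}
A hub labeling assigns a set of nodes $S(p)$ to each node $p$, such that
$S(u)\cap S(v)$ meets a shortest path between $u$ and $v$ for every pair $u,v$.
We follow the construction and the counting argument of~\cite{KUV19}. That
construction represents squared step sizes by long paths. To keep distances
logarithmic, we accumulate them in a counter that is part of the node.

\begin{proof}[Proof of Theorem~\ref{thm:hub}]
Let $d\ge2$ and $q=2^d$, and let $e_0,\dots,e_{d-1}$ be the unit vectors of
$\bbZ^d$. Define a digraph $\Gamma$ on the triples $(i,x,b)$ with $0\le i\le2d$,
$x\in\{0,\dots,3q-1\}^d$ and $0\le b\le2dq^2$. For $0\le t<q$, it has an arc of
\emph{type} $t$ from $(i,x,b)$ to $(i+1,\,x+te_{i\bmod d},\,b+t^2)$ whenever the
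latter is a node. Each node has at most one incoming and one outgoing arc of each
type. For $x,a\in\{0,\dots,q-1\}^d$ put
\[
  u=(0,x,0),\qquad y=(d,\,x+a,\,\|a\|^2),\qquad v=(2d,\,x+2a,\,2\|a\|^2).
\]
A path from $u$ to $v$ makes two steps $t_j$ and $t'_j$ in each coordinate $j$.
They satisfy $t_j+t'_j=2a_j$ and $\sum_j(t_j^2+t_j'^2)=2\|a\|^2$. These equations
give $\sum_j(t_j-t'_j)^2=0$. So there is exactly one such path, and it passes
through $y$.

We turn $\Gamma$ into an undirected graph of maximum degree $3$. Replace each
node by two complete binary trees with $q$ leaves, an in-tree and an out-tree,
and join their roots by an edge. Identify the node with the root of its in-tree.
An arc of type $t$ becomes an edge from leaf $t$ of the out-tree of its tail to
leaf $t$ of the in-tree of its head. The resulting graph is divided into levels,
with the node $(i,x,b)$ on level $i(2d+2)$, and every edge joins consecutive
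levels. So every path between $u$ and $v$ has length at least $L=2d(2d+2)$, and
those of length $L$ correspond to paths of $\Gamma$. Hence the shortest path
between $u$ and $v$ is unique and contains $y$.

Next attach a new path of length $L$ to every node, and make the far ends of
these paths the leaves of a new balanced binary tree. A path between old nodes
that uses a new node has length at least $2L$, so the shortest paths above remain
unique. The final graph has maximum degree $4$ and $n=2^{d^2+\Theta(d)}$ nodes.
Its diameter is $O(L+\log n)=O(\log n)$.

Given a hub labeling, let $S^*(p)$ be the set of nodes obtained by taking one
shortest path from $p$ to each of its hubs. Then $|S^*(p)|=O(|S(p)|\log n)$. For
$u,y,v$ as above, a common hub of $u$ and $v$ splits their shortest path into two
parts. Each part is itself a unique shortest path, and one of them contains $y$.
So $y\in S^*(u)$ or $y\in S^*(v)$. Each of the pairs $(u,y)$ and $(v,y)$
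determines $(x,a)$. Therefore $\sum_p|S^*(p)|\ge q^{2d}$, and the average number
of hubs is
\[
  \Omega\!\left(\frac{2^{2d^2}}{n\log n}\right)=\frac{n}{2^{O(\sqrt{\log n})}}.
  \qedhere
\]
\end{proof}

\section{Near-additive error}
We use the familiar split between nodes with large balls, which are close to a
landmark, and nodes with small balls (see, e.g., \cite{TZ05,ADKP16}).
Theorem~\ref{thm:hop} handles the paths on which all balls are small.

\begin{proof}[Proof of Theorem~\ref{thm:add}]
Let $h$ be the power of two in $[4/\eps,8/\eps)$, and let
$s=\floor{n^{c/\log^6(8/\eps)}}$. Call a node \emph{$r$-light} if at most $s$
nodes lie within distance $r$ of it. The label has two parts.
\begin{enumerate}
\item For each node whose component has more than $s$ nodes, take a set of $s+1$
  nodes nearest to it. Random sampling gives a set $Y$ of size $O(n\log n/s)$
  that meets all these sets. A node that is not $r$-light is then within
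  distance $r$ of $Y$. Every node stores its distances to the nodes of $Y$.
\item For $r=1,2,4,\dots,2^{\ceil{\log n}}$, let $G_r$ be the graph on $V(G)$
  that joins two $r$-light nodes if their distance is at most $r$. The length of
  the edge is this distance. The degrees of $G_r$ are at most $s$. Every node
  stores its label from Theorem~\ref{thm:hop} for each $G_r$.
\end{enumerate}
The total size is $O(hn\log^2n/s)$, as required.

The decoder returns the least of the values $\dist(u,y)+\dist(y,v)$ for $y\in Y$
and $\dist^h_{G_r}(u,v)$ for all $r$. None of them is less than $d=\dist(u,v)$.
Suppose $d$ is finite. Fix a shortest path, and let $r\ge1$ be the least power of
two with $d\le hr$. There are two cases.
\begin{itemize}
\item All nodes of the path are $r$-light. Then it splits into at most $h$ edges
  of $G_r$, and the answer is exact.
\item Some node of the path is within distance $r$ of $Y$. Then the answer is at
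  most $d+2r$. Either $r=1$, or $d>hr/2$ and hence $2r<4d/h\le\eps d$.
\end{itemize}
In both cases the error is at most $\max\{2,\eps d\}$.
\end{proof}

\end{document}
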